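\documentclass[leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumerate}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\EE}{{\mathbf E}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\hS}{\widehat S}
\newcommand{\oH}{\overline H}
\newcommand{\ou}{\overline u}
\newcommand{\oB}{\overline B}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Nonconvex Hamilton-Jacobi equations in dynamic environments]{Homogenization of nonconvex Hamilton-Jacobi equations in dynamic random environments}
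\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Hamilton-Jacobi equations with superlinear, nonconvex Hamiltonians homogenize in every dimension when the coefficients are stationary and have a finite range of dependence in time. No mixing in space is assumed. Under a condition at large gradients, the equation may also contain a degenerate diffusion and a white-in-time forcing. The rate of convergence is algebraic for Lipschitz data. For affine data it is $(\eps|\log\eps|)^{1/2}$, which is optimal.
\end{abstract}

\section{Introduction}

We study the behavior, over long times and large distances, of solutions of
\begin{equation}\label{E:first}
	\del_t u+H(Du,x,t)=0
\end{equation}
and
\begin{equation}\label{E:second}
	du+\left[G(D^2u,x,t)+H(Du,x,t)\right]dt=f(x,t)\cdot dB
\end{equation}
in $\RR^d\times(0,\infty)$. The coefficients $G$, $H$ and $f$ are random, $H$ grows superlinearly in $Du$, $G$ is degenerate elliptic, and $B$ is a Brownian motion in $\RR^{d_0}$. We regard \eqref{E:first} as the case $G=0$, $f=0$ of \eqref{E:second}.

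The function $u^\eps(x,t):=\eps u(x/\eps,t/\eps)$ solves
\begin{equation}\label{E:scaled}
	du^\eps+\left[G\Big(\eps D^2u^\eps,\frac x\eps,\frac t\eps\Big)+H\Big(Du^\eps,\frac x\eps,\frac t\eps\Big)\right]dt=\eps^{1/2}f\Big(\frac x\eps,\frac t\eps\Big)\cdot dB^\eps,
\end{equation}
with $B^\eps(t):=\eps^{1/2}B(t/\eps)$. The equation homogenizes if there is a deterministic $\oH$ such that, when $u^\eps(\cdot,0)=u_0$, the functions $u^\eps$ converge to the solution of
\begin{equation}\label{E:effective}
	\del_t\ou+\oH(D\ou)=0\quad\text{in }\RR^d\times(0,\infty),\qquad \ou(\cdot,0)=u_0.
\end{equation}

For convex Hamiltonians, homogenization rests on the subadditive ergodic theorem. Without convexity it can fail in stationary ergodic media, and the problem is to find probabilistic assumptions that restore it. We show that a finite range of dependence in the time variable alone is enough. The main obstacle is that solutions of time-dependent equations with superlinear growth obey no Lipschitz bound that is uniform in time. There is therefore no evident bound on the speed of propagation, or on the effect of changing the environment during one unit of time.

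\subsection{Main results}
The environment $(G,H,f)$ is a random triple of continuous functions, defined for $(x,t)\in\RR^d\times\RR$ and independent of $B$. We assume that
\begin{equation}\label{A:random}
	\left\{
	\begin{aligned}
	&\text{its law is invariant under translations of $(x,t)$ by $\ZZ^{d+1}$, and,}\\
	&\text{for $k\in\ZZ$, its restrictions to $\{t\le k\}$ and $\{t\ge k+1\}$ are independent.}
	\end{aligned}
	\right.
\end{equation}
Any finite range of dependence reduces to this one by scaling. We also assume that, for some deterministic $A\ge1$ and $q>1$,
\begin{equation}\label{A:growth}
	\frac1A|p|^q-A\le H(p,x,t)\le A|p|^q+A.
\end{equation}
The first result places no restriction on the shape of $H$.

\begin{theorem}\label{T:first}
Let $G=0$ and $f=0$, and assume \eqref{A:random}, \eqref{A:growth} and
\begin{equation}\label{A:Lip}
	|H(p,x,t)-H(p',x',t')|\le A(1+|p|+|p'|)^q\left(|p-p'|+|x-x'|+|t-t'|\right).
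\end{equation}
Then there exist $\sigma=\sigma(d,q,A)>0$ and a deterministic, locally H\"older continuous $\oH:\RR^d\to\RR$, which satisfies \eqref{A:growth} with a larger constant, such that the following hold. For all $K,R,\gamma\ge1$ there is $C=C(d,q,A,K,R,\gamma)$ such that, for $0<\eps\le1/2$, the solutions of \eqref{E:scaled} and \eqref{E:effective} with initial datum $u_0$ satisfy
\begin{equation}\label{E:rateaffine}
	\PP\bigg(\sup_{\substack{u_0\ \mathrm{affine}\\ \Lip(u_0)\le K}}\ \sup_{B_R\times[0,R]}|u^\eps-\ou|>C\big(\eps|\log\eps|\big)^{1/2}\bigg)\le C\eps^\gamma
\end{equation}
and
\begin{equation}\label{E:rateLip}
	\PP\bigg(\sup_{\Lip(u_0)\le K}\ \sup_{B_R\times[0,R]}|u^\eps-\ou|>C\eps^\sigma\bigg)\le C\eps^\gamma.
\end{equation}
Moreover, with probability one, $u^\eps\to\ou$ locally uniformly as $\eps\to0$ for every uniformly continuous $u_0$.
\end{theorem}

For \eqref{E:second}, we take $G$ to be an Isaacs operator,
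\begin{equation}\label{A:G}
	G(X,x,t)=\inf_a\sup_b\left\{-\tr\left(\Sigma_{ab}\Sigma_{ab}^T(x,t)X\right)\right\},\qquad |\Sigma_{ab}|\le A,\quad \Lip_x(\Sigma_{ab})\le A,
\end{equation}
which may degenerate. We assume that the following derivatives are continuous and satisfy
\begin{equation}\label{A:f}
	|f|+|Df|+|D^2f|+|D^3f|+|\del_tf|+|D\del_tf|\le A
\end{equation}
and
\begin{equation}\label{A:H2}
	|D_pH|\le A(1+|p|)^{q-1},\qquad |D_xH|\le A(1+|p|)^q,\qquad p\cdot D_pH-H\ge\frac1A|p|^q-A.
\end{equation}
The last inequality is a usual condition in the well-posedness theory of viscous equations with superlinear growth. It concerns only large gradients, so $H$ may have any shape on a bounded set of $p$.

\begin{theorem}\label{T:second}
Assume \eqref{A:random}, \eqref{A:growth} and \eqref{A:G}--\eqref{A:H2}, and that either $q>2$ or $G=0$. Then the conclusions of Theorem \ref{T:first} hold, with $\sigma=1/(5q)$ and with constants that depend also on $d_0$.
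\end{theorem}

The rate in \eqref{E:rateaffine} cannot be improved in either theorem; see Section \ref{S:apps}. We do not expect $\sigma$ to be optimal. Note also that \eqref{A:random} allows a deterministic periodic coefficient $f(x)$, but not a random one that is frozen in time.

The proofs start from an idea of Cardaliaguet and Seeger \cite{CSe}. If one gives up part of the coercivity and pays a random constant, then a solution of \eqref{E:second} is trapped between solutions of two homogeneous equations $\del_tw+c_\pm|Dw|^q=0$. In \cite{CSe}, this is used at small scales to improve the oscillation. We use it at the unit scale to compare different realizations of the environment.

The two homogeneous equations are time changes of one another. Hence, up to additive constants, whatever one realization does to the solution in a unit of time, any other does in a bounded number of units. By stationarity, the \emph{expected time} at which the solution reaches a given level then changes by a bounded amount when one time slab is resampled, however large the gradient is. These passage times therefore have at most diffusive fluctuations, and their means turn out to be almost additive in the level.

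\subsection{Background}
Stochastic homogenization of convex equations is due to Souganidis \cite{So} and Rezakhanlou and Tarver \cite{RT}. Time-dependent convex problems were treated by Kosygina and Varadhan \cite{KV}, Schwab \cite{Sc}, Jing, Souganidis and Tran \cite{JST}, and, with white-in-time forcing, Seeger \cite{Se}. In that setting H\"older estimates \cite{CC,CSi,CSe} take the place of Lipschitz bounds, which fail in general \cite{KKS}. For convex first-order equations with unit range of dependence in time, Guo, Jing, Tran and Zhang \cite{GJTZ} obtained the exponent $1/2$ for large-time averages, up to slowly varying factors.

For nonconvex equations, Ziliotto \cite{Z} and Feldman and Souganidis \cite{FS} showed that stationarity and ergodicity do not suffice; see \cite{FFZ,Jin} for viscous examples. In time-independent media, positive results include the one-dimensional case \cite{ATY} and, under a finite range of dependence in space, positively homogeneous Hamiltonians (Armstrong and Cardaliaguet \cite{AC}) and Hamiltonians with star-shaped sublevel sets \cite{FS}.

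The nonconvex work closest to ours is that of Davini, Saona and Ziliotto \cite{DSZ}, which follows the discrete model of Garnier and Ziliotto \cite{GZ}. It treats first-order equations that are globally Lipschitz in the gradient and whose dynamics are oriented in a fixed direction, which plays the part of time. There the speed is bounded, and each slab has a bounded effect on the solution. We know of no earlier result for general nonconvex superlinear Hamiltonians in media that are random in both space and time.

Several tools are borrowed. The martingale method goes back to Kesten \cite{Ke} and, for Hamilton-Jacobi equations, to \cite{ACS}. The use of concentration and comparison in place of the subadditive theorem is from \cite{AC}. The bound on the increments of a passage time through monotonicity is close in spirit to Aldous \cite{Al}. The step from affine to general data adapts the error analysis of monotone schemes \cite{CL}, and the comparison of $\mu u$ with $v$ in Section \ref{S:second} is a classical device; see for instance \cite{DL}.

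\subsection{Organization of the paper}
Section \ref{S:prelim} contains the notion of solution and the comparison with homogeneous equations. In Section \ref{S:criterion}, we reduce both theorems to a comparison principle and a polynomial bound on the domain of dependence. These are proved for first and second order equations in Sections \ref{S:first} and \ref{S:second}. Examples are given in Section \ref{S:apps}, and two probabilistic lemmas are proved in Appendix \ref{S:app}.

\subsection{Notation}
We write $q'=q/(q-1)$, $\jb{x}=(1+|x|^2)^{1/2}$, $\ell_p(x)=p\cdot x$, and
\[
	\Gamma(r):=\big((r+2)\log(r+2)\big)^{1/2}.
\]
For a symmetric matrix $X$, $m_+(X):=\max_{|v|\le1}v\cdot Xv$. The norm of $\Sigma_{ab}$ is the Frobenius norm. We set $\nu=0$ if $G=0$ and $\nu=A^2$ otherwise, so that
\[
	G(X,x,t)-G(X+Y,x,t)\le\nu m_+(Y),
\]
and $\nu>0$ implies $q>2$. The space of uniformly continuous, possibly unbounded, functions on $\RR^d$ is $UC$. The letters $i,j,k,n,N$ denote nonnegative integers. Unless stated otherwise, $C$ and $c$ are positive deterministic constants that depend only on $d,d_0,q,A$ and on the parameters $K,R,\gamma$ of the statement being proved.

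\section{Preliminaries}\label{S:prelim}

In this section and the next, the hypotheses of one of the two theorems are in force.

\subsection{Pathwise viscosity solutions}
Given a $C^1$ path $\oB$, set
\[
	\xi(x,t):=f(x,t)\cdot(B-\oB)(t),\qquad h(x,t):=\del_tf\cdot(B-\oB)-f\cdot\dot\oB.
\]

\begin{definition}
A function $u$ is a solution of \eqref{E:second} on $[s,t]$ if it is uniformly continuous on $\RR^d\times[s,t]$ and $\tilde u:=u-\xi$ is a viscosity solution of
\begin{equation}\label{E:transformed}
	\del_t\tilde u+G(D^2\tilde u+D^2\xi,x,t)+H(D\tilde u+D\xi,x,t)+h(x,t)=0.
\end{equation}
\end{definition}

Changing $\oB$ changes $\tilde u$ by a function that is $C^2$ in $x$ and $C^1$ in $t$, so the definition does not depend on $\oB$. The usual choice is $\oB=0$. We use instead the path given by the next lemma, which is proved in the appendix.

\begin{lemma}\label{L:path}
There are a $C^1$ path $\oB$ and i.i.d.\ positive integer random variables $\mathcal N_k$, with moments of all orders, such that $\mathcal N_k$ is a fixed function of the increments of $B$ on $[k,k+1]$ and
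\[
	\oB(k)=B(k),\qquad |B-\oB|\le1,\qquad \int_k^{k+1}|\dot\oB|\,dt\le\mathcal N_k.
\]
\end{lemma}

Put $b(t):=1+|\dot\oB(t)|$. For \eqref{E:first} we take $b=1$ and $\mathcal N_k=1$. The function $\xi$ vanishes at integer times, its spatial derivatives up to order three are bounded by $A$, and $|h|+|Dh|\le Cb$. Hence, for a deterministic $A_1\ge1$, every solution satisfies
\begin{equation}\label{E:ineq}
	\left\{
	\begin{aligned}
	&\del_t\tilde u-\nu m_+(D^2\tilde u)+A_1^{-1}|D\tilde u|^q\le A_1b(t),\\
	&\del_t\tilde u+\nu m_+(-D^2\tilde u)+A_1|D\tilde u|^q\ge-A_1b(t).
	\end{aligned}
	\right.
\end{equation}

\subsection{Comparison with homogeneous equations}
For $a>0$ and $\phi\in UC$, define the Hopf-Lax operator
\[
	Q_a\phi(x):=\inf_{y\in\RR^d}\left\{\phi(y)+a^{1-q'}|x-y|^{q'}\right\},\qquad Q_0\phi:=\phi.
\]
It maps $UC$ to itself, preserves order, and is nonincreasing in $a$. Moreover, $Q_aQ_{a'}=Q_{a+a'}$. For some $c_q>0$, we have $Q_a\ell_p=\ell_p-c_qa|p|^q$, and $Q_a\phi\ge\phi-c_qaK^q$ if $\phi$ is $K$-Lipschitz.

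The following is a unit-scale version of the comparison lemmas of \cite[Section 2.3]{CSe}. We prove it with barriers, the first of which is from \cite{CSi}.

\begin{lemma}\label{L:trap}
There exist $\Lambda\ge2$ and an integer $C_0\ge\Lambda^2$ such that, with $\DD_k:=C_0\mathcal N_k$, every solution on $[s,t]\subset[k,k+1]$ satisfies
\[
	Q_\Lambda u(\cdot,s)-\DD_k\le u(\cdot,t)\le Q_{(t-s)/\Lambda}u(\cdot,s)+\DD_k-1.
\]
\end{lemma}

\begin{proof}
Translate time so that $s=0$. Since $|u-\tilde u|\le A$ and $\int_0^tb\le2\mathcal N_k$, it is enough to treat uniformly continuous functions $z$ that satisfy one of the inequalities \eqref{E:ineq} with right-hand side zero, and to obtain a deterministic constant in place of $\DD_k$.

\emph{Step 1: the upper bound.} If $\nu=0$, then $U:=C_1t^{1-q'}|x|^{q'}$ satisfies $\del_tU+A_1^{-1}|DU|^q\ge0$ for $C_1$ large.

If $\nu>0$, then $q'<2$. Let $\varrho:=(|x|^2+t)^{1/2}$ and $U_0:=C_1t^{1-q'}\varrho^{q'}$. We have
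\begin{gather*}
	\del_tU_0\ge-C_1(q'-1)t^{-q'}\varrho^{q'},\qquad m_+(D^2U_0)\le C_1q't^{-q'/2},\\
	|DU_0|^q=(C_1q')^qt^{-q'}\varrho^{q'}(|x|/\varrho)^q.
\end{gather*}
For $C_1$ large, $\del_tU_0+A_1^{-1}|DU_0|^q\ge0$ where $|x|^2\ge t$. Elsewhere, $t^{-q'}\varrho^{q'}\le2t^{-q'/2}$. Therefore, for $C_2$ large, $U:=U_0+C_2t^{1-q'/2}$ satisfies
\[
	\del_tU-\nu m_+(D^2U)+A_1^{-1}|DU|^q\ge0.
\]

In both cases $0\le U-C_1t^{1-q'}|x|^{q'}\le C$ for $0<t\le1$. Fix $y$ and $\delta>0$. By uniform continuity, a positive supremum of $z(x,t)-z(y,0)-U(x-y,t)-\delta t$ would be attained at a positive time, which contradicts the subsolution property. Thus $z(x,t)\le z(y,0)+U(x-y,t)$, and the upper bound holds if $\Lambda^{q'-1}\ge C_1$.

\emph{Step 2: the lower bound.} Let $a(t):=\Lambda(1-t/2)\ge1$ and
\[
	V(y,t):=-a(t)^{1-q'}\jb{y}^{q'}-2\nu t.
\]
Then
\[
	\del_tV=-\tfrac12(q'-1)\Lambda a^{-q'}\jb y^{q'}-2\nu,\qquad |DV|^q\le(q')^qa^{-q'}\jb y^{q'},
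\]
and $m_+(-D^2V)\le2$ if $q'<2$. Hence $\del_tV+\nu m_+(-D^2V)+A_1|DV|^q\le0$ for $\Lambda$ large. For fixed $x$, the inequality
\[
	z(y,t)\ge Q_\Lambda z(\cdot,0)(x)+V(y-x,t)
\]
holds at $t=0$ by the definition of $Q_\Lambda$. Since $-V$ grows superlinearly, the argument of Step 1 extends it to $t\le1$. We conclude by taking $y=x$.
\end{proof}

In particular, every solution on $[k,k+1]$ satisfies
\begin{equation}\label{E:between}
	u(\cdot,k+1)-\DD_k\le u(\cdot,t)\le u(\cdot,k)+\DD_k\qquad\text{for }k\le t\le k+1.
\end{equation}

\subsection{H\"older regularity and solution operators}
We use the following estimate of Cardaliaguet and Silvestre \cite{CSi}. It is also the case $f=0$ of \cite[Theorems 3.1 and 4.1]{CSe}.

\begin{lemma}\label{L:holder}
Let $A_1\ge1$, $q>1$ and $\nu\ge0$, with $q>2$ if $\nu>0$. There exist $\alpha\in(0,1)$ and $C>0$, depending only on $d,q,A_1,\nu$, such that every continuous $\tilde u:B_1\times[-1,0]\to[0,1]$ that satisfies \eqref{E:ineq} with $b=1$ has $C^\alpha$ seminorm at most $C$ on $B_{1/2}\times[-1/2,0]$.
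\end{lemma}

In Sections \ref{S:first} and \ref{S:second} we prove the comparison principle
\begin{equation}\label{CP}
	\text{if $u,v$ are solutions on $[j,j+N]$ and $u(\cdot,j)\le v(\cdot,j)$, then $u\le v$,}
\end{equation}
for all coefficients that satisfy the structural hypotheses and all continuous paths $B$. It has the following consequence.

\begin{lemma}\label{L:wellposed}
Assume \eqref{CP}. For each $\phi\in UC$ there is a unique solution $t\mapsto S_{j,t}\phi$, $t\ge j$, equal to $\phi$ at time $j$. The operators $S_{j,t}$ preserve order, commute with the addition of constants, and satisfy $S_{k,t}S_{j,k}=S_{j,t}$. The value $S_{j,t}\phi(x)$ is a measurable function of $\phi$, the environment on $[j,t]$, and the increments of $B$ on $[j,t]$.
\end{lemma}

\begin{proof}
In this proof, constants may depend on the path $B$, on $\phi$, and on the time interval. Let $\phi$ have bounded first and second derivatives, and let $\chi$ be a smooth cutoff equal to $1$ near the origin. In \eqref{E:transformed}, replace $H(p+D\xi,x,t)$ by
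\[
	\chi(p/i)H(p+D\xi,x,t)+(1-\chi(p/i))|p|^q.
\]
This Hamiltonian is Lipschitz in $x$ uniformly in $p$, so the standard theory \cite{CIL,GGIS} gives a solution $\tilde u_i$, and $|\tilde u_i-\phi|\le C(t-j)$ uniformly in $i$. The $\tilde u_i$ satisfy \eqref{E:ineq} uniformly in $i$. By Lemma \ref{L:holder}, suitably rescaled, they have a common modulus of continuity on bounded time intervals. A subsequence converges to a solution. General $\phi\in UC$ are reached by uniform approximation and \eqref{CP}, which also gives uniqueness and the algebraic properties.

Suppose that the coefficients (with the derivatives of $f$), the paths $B$, and $K$-Lipschitz data converge locally uniformly. The same estimates, applied with $\oB=0$, together with stability and uniqueness show that the solutions converge. This gives measurability for Lipschitz data. A general $\phi$ is the uniform limit of $\inf_y\{\phi(y)+i|\cdot-y|\}$.
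\end{proof}

Iterating Lemma \ref{L:trap} gives
\begin{equation}\label{E:crude}
	Q_{n\Lambda}\phi-\sum_{k=j}^{j+n-1}\DD_k\le S_{j,j+n}\phi\le Q_{n/\Lambda}\phi+\sum_{k=j}^{j+n-1}\DD_k.
\end{equation}

\section{A criterion for homogenization}\label{S:criterion}

Throughout this section we assume \eqref{CP} and the following bound on the domain of dependence. There is $\beta\ge1$ and, for each $K\ge1$, a constant $C_K$ such that
\begin{equation}\label{DD}
	\left\{
	\begin{aligned}
	&\text{if $\phi,\psi$ are $K$-Lipschitz, $N\ge1$, and $\phi\le\psi$ in $B_{C_KN^\beta}(x)$, then}\\
	&S_{j,j+n}\phi(x)\le S_{j,j+n}\psi(x)+\frac{C_K}N\sum_{k=j}^{j+N-1}\DD_k\quad\text{for all $j\ge0$ and $n\le N$.}
	\end{aligned}
	\right.
\end{equation}
Constants may depend on $\beta$ and on the $C_K$.

\begin{theorem}\label{T:criterion}
If \eqref{CP} and \eqref{DD} hold, then so do the conclusions of Theorem \ref{T:first}, with $\sigma=1/(5\beta)$.
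\end{theorem}

\subsection{Concentration of passage times}
We first normalize the evolution so that it decreases in time. Define
\[
	\hS_{j,j+n}\phi:=S_{j,j+n}\phi-\sum_{k=j}^{j+n-1}\DD_k,\qquad P_a\phi:=Q_{a/\Lambda}\phi-a.
\]
The operators $P_a$ preserve order, $P_aP_{a'}=P_{a+a'}$, and $P_a\phi\le\phi-a$. Since $\DD_k\ge\Lambda^2$, Lemma \ref{L:trap} gives
\begin{equation}\label{E:sandwich}
	P_{3\DD_k}\phi\le\hS_{k,k+1}\phi\le P_1\phi\qquad\text{for all }\phi\in UC.
\end{equation}
We introduce the passage time and its mean,
\[
	\tau_j(\phi):=\min\{n\ge0:\hS_{j,j+n}\phi(0)\le0\},\qquad\Theta(\phi):=\EE\,\tau_j(\phi).
\]
Both are nondecreasing in $\phi$, and $\tau_j(\phi)\le\lceil\phi(0)_+\rceil$. By stationarity, $\Theta$ does not depend on $j$. As $n\mapsto\hS_{j,j+n}\phi(0)$ is decreasing,
\begin{equation}\label{E:restart}
	\max\{\tau_0(\phi),i\}=i+\tau_i(\hS_{0,i}\phi).
\end{equation}
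By \eqref{E:sandwich}, $\hS_{0,i}\phi\le P_i\phi$, and $P_i\phi$ is deterministic. Taking expectations in \eqref{E:restart} gives the main inequality of the paper:
\begin{equation}\label{E:key}
	\Theta(\phi)\le i+\Theta(P_i\phi)\qquad\text{for all $\phi\in UC$ and $i\ge0$}.
\end{equation}
Neither \eqref{E:key} nor the next estimate depends on the modulus of continuity of $\phi$.

\begin{proposition}\label{P:conc}
For every $\gamma\ge1$ there is $C$ such that, for all $N\ge1$ and all deterministic $\phi\in UC$ with $\phi(0)\le N$,
\[
	\PP\big(|\tau_0(\phi)-\Theta(\phi)|>C\Gamma(N)\big)\le CN^{-\gamma}.
\]
\end{proposition}

\begin{proof}
Let $\FF_0$ be trivial. For $k\ge1$, let $\FF_k$ be generated by the environment on $\{t\le k\}$ and by $B$ on $[0,k+1]$. Write $\tau:=\tau_0(\phi)$ and $w_k:=\hS_{0,k}\phi$. For $k\ge1$, the function $w_k$ and the variables $\DD_0,\dots,\DD_k$ are $\FF_k$-measurable, and $\DD_k$ is independent of $\FF_{k-1}$. By \eqref{A:random}, the map $\tau_{k+1}(\cdot)$ is independent of $\FF_k$. Since $\tau\le N$, the variable $\tau$ is $\FF_N$-measurable.

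Fix $1\le k\le N$ and set $\Delta_k:=\EE[\tau\,|\,\FF_k]-\EE[\tau\,|\,\FF_{k-1}]$. The event $\{\tau\le k-1\}$ belongs to $\FF_{k-1}$, and $\Delta_k=0$ on it. Let $Z:=3(\DD_{k-1}+\DD_k)$, which is an $\FF_k$-measurable integer. By \eqref{E:sandwich},
\[
	P_Zw_{k-1}\le w_{k+1}\le w_{k-1}.
\]
On $\{\tau\ge k\}$, the identity \eqref{E:restart} with $i=k+1$ therefore gives
\[
	k+\tau_{k+1}(P_Zw_{k-1})\le\tau\le k+1+\tau_{k+1}(w_{k-1}).
\]
We condition on $\FF_k$, using the independence of $\tau_{k+1}(\cdot)$, and then apply \eqref{E:key} with $i=Z$. On $\{\tau\ge k\}$ this yields
\[
	-Z\le\EE[\tau\,|\,\FF_k]-k-\Theta(w_{k-1})\le1.
\]
Since $\Theta(w_{k-1})$ is $\FF_{k-1}$-measurable, it follows that
\[
	|\Delta_k|\le1+Z+\EE[Z\,|\,\FF_{k-1}]\le C(\DD_{k-1}+\DD_k).
\]
Hence $\sum_{k=1}^N(\Delta_k^2+\EE[\Delta_k^2\,|\,\FF_{k-1}])\le C\sum_{k=0}^N\DD_k^2$, and Lemma \ref{L:martingale} applies.
\end{proof}

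\subsection{Affine data}

\begin{proposition}\label{P:affine}
There is a deterministic, locally H\"older continuous $\oH$, with $c|p|^q-C\le\oH(p)\le C|p|^q+C$, such that the following holds. For all $K,\gamma\ge1$ and $N\ge1$, with probability at least $1-CN^{-\gamma}$, we have
\begin{equation}\label{E:affine}
	\big|S_{j,t}\ell_p(x)-p\cdot x+(t-j)\oH(p)\big|\le C\Gamma(N)\quad\text{and}\quad\sum_{k=j}^{j+N}\DD_k^2\le CN
\end{equation}
for all $|p|\le K$, $|x|\le N^\gamma$, $0\le j\le N^\gamma$ and $t\in[j,j+N]$.
\end{proposition}

\begin{proof}
By enlarging $C$, we may assume that $N$ is large.

\emph{Step 1: notation.} Fix $|p|\le K$, and let $\ell:=\ell_p$ and $v_{j,n}:=\hS_{j,j+n}\ell-\ell$. From \eqref{E:sandwich},
\begin{equation}\label{E:vbounds}
	-C\sum_{k=j}^{j+n-1}\DD_k\le v_{j,n}\le-n,
\end{equation}
and
\begin{equation}\label{E:lattice}
	v_{j,n+1}(x)\le v_{j,n}(y)+C\qquad\text{if }|x-y|\le\sqrt d.
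\end{equation}
For $y\in\ZZ^d$ and $\lambda\in\RR$, set
\[
	\tau(j,y,\lambda):=\min\{n\ge0:v_{j,n}(y)\le-\lambda\},\qquad\theta(\lambda):=\Theta(\ell+\lambda).
\]
By stationarity, $\tau(j,y,\lambda)$ has the law of $\tau_0(\ell+\lambda)$. The function $\theta$ is nondecreasing and vanishes on $(-\infty,0]$, and \eqref{E:key} gives $\theta(\lambda+i)\le\theta(\lambda)+i$.

\emph{Step 2: almost additivity.} We claim that
\begin{equation}\label{E:additive}
	|\theta(\lambda+\lambda')-\theta(\lambda)-\theta(\lambda')|\le C\Gamma(\lambda+\lambda')\qquad\text{for }\lambda,\lambda'\ge0.
\end{equation}
In this step, let $N:=\lceil2(\lambda+\lambda')\rceil$, which we may again assume to be large. Put $\rho:=C_{K+1}N^\beta$, $s:=C_1\Gamma(N)$, and
\[
	n_+:=\lceil\theta(\lambda)+s\rceil+1\le N,\qquad n_-:=\lfloor\theta(\lambda)-s\rfloor-2.
\]
For a suitable $C_1$, Proposition \ref{P:conc} and Lemma \ref{L:martingale} show that, with probability at least $1/2$, we have $\sum_{k\le2N}\DD_k\le CN$ and
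\begin{equation}\label{E:goodtau}
	|\tau(0,y,\lambda)-\theta(\lambda)|\le s\qquad\text{for all $y\in\ZZ^d$ with $|y|\le N^{\beta+1}$}.
\end{equation}
We work on this event.

By \eqref{E:goodtau} and \eqref{E:lattice}, $v_{0,n_+}\le-\lambda+C$ in $B_{\rho+N}$. Since $v_{0,n_+}\le0$ everywhere,
\[
	\hS_{0,n_+}\ell\le\ell-\lambda+C+(|\cdot|-\rho)_+\qquad\text{in }\RR^d.
\]
We apply $\hS_{n_+,n_++n}$ to both sides and use \eqref{DD} to remove the last term. For a deterministic $C_2$, this gives
\[
	v_{0,n_++n}(0)\le-\lambda+C_2+v_{n_+,n}(0)\qquad\text{for }n\le N.
\]
Since $\tau(n_+,0,\lambda'+C_2)\le N$, we deduce that
\begin{equation}\label{E:tauupper}
	\tau(0,0,\lambda+\lambda')\le n_++\tau(n_+,0,\lambda'+C_2).
\end{equation}

Suppose next that $n_-\ge0$. By \eqref{E:vbounds}, $v_{0,n_-}\ge-C_3N$ everywhere. By \eqref{E:goodtau} and \eqref{E:lattice}, $v_{0,n_-}\ge-\lambda-C$ in $B_{\rho+C_3N}$. Hence $\hS_{0,n_-}\ell\ge\ell-\lambda-C-(|\cdot|-\rho)_+$, and, after enlarging $C_2$,
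\[
	v_{0,n_-+n}(0)\ge-\lambda-C_2+v_{n_-,n}(0)\qquad\text{for }n\le N.
\]
Together with $\tau(0,0,\lambda)>n_-$, this gives
\begin{equation}\label{E:taulower}
	\tau(0,0,\lambda+\lambda')\ge n_-+\tau(n_-,0,\lambda'-C_2).
\end{equation}

The three passage times in \eqref{E:tauupper} and \eqref{E:taulower} have deterministic starting times and levels. By Proposition \ref{P:conc}, they are all within $s$ of their means with probability greater than $1/2$. The two events intersect, and \eqref{E:additive} follows because $|\theta(\lambda'\pm C_2)-\theta(\lambda')|\le C_2+1$. If $n_-<0$, then $\theta(\lambda)\le s+2$, and the lower bound in \eqref{E:additive} follows from $\theta(\lambda+\lambda')\ge\theta(\lambda')$.

\emph{Step 3: the effective Hamiltonian.} We have $\sum_{i\ge0}2^{-i}\Gamma(2^{i+1}\lambda)\le C\Gamma(\lambda)$. By \eqref{E:additive}, the limit of $2^{-i}\theta(2^i\lambda)$ therefore exists and is within $C\Gamma(\lambda)$ of $\theta(\lambda)$. The limit is additive and nondecreasing in $\lambda\ge0$, hence linear. So, for some $\kappa=\kappa(p)$,
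\begin{equation}\label{E:linear}
	|\theta(\lambda)-\kappa\lambda|\le C\Gamma(\lambda)\qquad\text{for }\lambda\ge0.
\end{equation}
By \eqref{E:vbounds} and Markov's inequality, $\PP(\tau(0,0,\lambda)\le n)\le Cn/\lambda$. Thus $c\le\kappa\le1$. We define
\[
	\oH(p):=\frac1{\kappa(p)}-\EE\DD_0.
\]

Let $n\le N$ and $\lambda_\pm:=(n\pm C_4\Gamma(N))/\kappa$. If $C_4$ is large, then Proposition \ref{P:conc} and \eqref{E:linear} give
\[
	\tau(j,y,\lambda_-)\le n<\tau(j,y,\lambda_+)
\]
with probability at least $1-CN^{-\gamma}$. This means that $-\lambda_+<v_{j,n}(y)\le-\lambda_-$. By Lemma \ref{L:martingale}, $\sum_{k=j}^{j+n-1}\DD_k$ is within $C\Gamma(N)$ of $n\EE\DD_0$ with the same probability. Therefore, for every $\gamma$ and all $j\ge0$, $y\in\ZZ^d$ and $n\le N$,
\begin{equation}\label{E:pointwise}
	\PP\left(\big|S_{j,j+n}\ell_p(y)-p\cdot y+n\oH(p)\big|>C\Gamma(N)\right)\le CN^{-\gamma}.
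\end{equation}
The growth bounds for $\oH$ follow from \eqref{E:pointwise} and \eqref{E:crude}.

\emph{Step 4: uniformity.} For $|p|,|p'|\le K$ and $n\le N$, \eqref{DD} gives
\begin{equation}\label{E:inp}
	\big|(S_{j,j+n}\ell_p-\ell_p)-(S_{j,j+n}\ell_{p'}-\ell_{p'})\big|\le CN^\beta|p-p'|+\frac CN\sum_{k=j}^{j+N-1}\DD_k.
\end{equation}
Combining this with \eqref{E:pointwise} for $n=N$, on an event of positive probability, we find
\[
	N|\oH(p)-\oH(p')|\le C\Gamma(N)\qquad\text{if }|p-p'|\le N^{-\beta}.
\]
In particular, $\oH$ is locally H\"older continuous.

We now apply \eqref{E:pointwise} and Lemma \ref{L:martingale} with $N+1$ in place of $N$ and with a much larger exponent. A union bound gives \eqref{E:affine} for all integer times, all lattice points, and all $p$ in an $N^{-\beta}$-net of $B_K$, since there are polynomially many of these. On this event the relevant $\DD_k$ are at most $C\sqrt N$. The estimate then extends to all $|p|\le K$ by \eqref{E:inp}, to all $x$ by \eqref{E:lattice}, and to all $t$ by \eqref{E:between}.
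\end{proof}

\subsection{General data}
Since $\oH$ is continuous, \eqref{E:effective} is well posed in $UC$ and satisfies the comparison principle. If $u_0$ is $K$-Lipschitz, then $\ou$ is $K$-Lipschitz in $x$ and $K'$-Lipschitz in $t$, where $K':=1+\max_{|p|\le K}|\oH(p)|$.

\begin{proposition}\label{P:general}
For all $K,\gamma\ge1$ and all integers $T\ge1$, with probability at least $1-CT^{-\gamma}$,
\[
	\sup_{\Lip(u_0)\le K}\ \sup_{(x,t)\in B_T\times[0,T]}|S_{0,t}u_0(x)-\ou(x,t)|\le CT^{1-1/(5\beta)}.
\]
\end{proposition}

\begin{proof}
We may assume that $T$ is large. Set
\[
	N:=\lfloor T^{1/(2\beta)}\rfloor,\qquad J:=\lceil T/N\rceil,\qquad\eta:=T/\sqrt N,\qquad\rho:=C_{K+1}N^\beta.
\]
By Proposition \ref{P:affine} with a larger exponent, with probability at least $1-CT^{-\gamma}$ the bounds \eqref{E:affine} hold for all $|p|\le K$, $|x|\le T^3$ and $j\le2T$. We work on this event, and write $u(\cdot,t):=S_{0,t}u_0$.

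\emph{Step 1: regularization.} For $t\ge0$, let $t^*:=t+3K'\eta$ and
\[
	W(x,t):=\min_{y\in\RR^d,\ s\ge0}\left\{\ou(y,s)+\frac{|x-y|^2+(t^*-s)^2}{2\eta}\right\}.
\]
Then $W$ is $K$-Lipschitz in $x$ and $|W-\ou|\le C\eta$. Let $(y,s)$ be a minimizer for $(x,t)$, and put $p:=(x-y)/\eta$ and $a:=(t^*-s)/\eta$. We have $|p|\le K$ and $|a|\le2K'$, so that $s>0$. The supersolution property of $\ou$ gives $a+\oH(p)\ge0$. Using $(y,s)$ as a competitor, we obtain, for $t\ge N$ and $z\in B_\rho(x)$,
\begin{equation}\label{E:parabola}
	\begin{split}
	W(z,t-N)&\le W(x,t)+p\cdot(z-x)-aN+\frac{\rho^2+N^2}{2\eta}\\
	&\le W(x,t)+p\cdot(z-x)+N\oH(p)+C\sqrt N.
	\end{split}
\end{equation}

\emph{Step 2: induction.} By \eqref{E:crude}, $u-W\le C_1T$ in $\RR^d$ at the times $iN$, $i\le J$. Let
\[
	R_i:=T+(J-i)(\rho+C_1T)\le T^3.
\]
We claim that, for suitable $C_2$ and $C_3$,
\begin{equation}\label{E:induction}
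	u(\cdot,iN)\le W(\cdot,iN)+E_i\quad\text{in }B_{R_i},\qquad E_i:=C_2\eta+iC_3\Gamma(N).
\end{equation}
This holds for $i=0$. Assume it for some $i<J$, and fix $x\in B_{R_{i+1}}$. Then
\[
	u(\cdot,iN)\le\phi:=W(\cdot,iN)+E_i+(|\cdot-x|-\rho)_+\qquad\text{in }\RR^d.
\]
The function $\phi$ is $(K+1)$-Lipschitz. By \eqref{E:parabola} with $t=(i+1)N$, in $B_\rho(x)$ it lies below an affine function of slope $p$. Hence \eqref{DD} and \eqref{E:affine} give
\[
	u(x,(i+1)N)\le S_{iN,(i+1)N}\phi(x)\le W(x,(i+1)N)+E_i+C\Gamma(N),
\]
where $C$ does not depend on $C_3$. This proves \eqref{E:induction}.

\emph{Step 3: conclusion.} The same argument with the sup-convolution of $\ou$ gives the corresponding lower bound. Intermediate times cost at most $CN$, by \eqref{E:between}. Thus, in $B_T\times[0,T]$,
\[
	|u-\ou|\le C\big(\eta+J\Gamma(N)+N\big)\le CT\sqrt{\frac{\log N}N}\le CT^{1-1/(5\beta)}.\qedhere
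\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:criterion}]
The rescaling preserves Lipschitz constants and leaves \eqref{E:effective} invariant. Hence \eqref{E:rateaffine} and \eqref{E:rateLip} follow from Propositions \ref{P:affine} and \ref{P:general}, with $N$ and $T$ equal to $\lceil R/\eps\rceil$. By the Borel-Cantelli lemma, almost surely the estimate of Proposition \ref{P:general} holds for each integer $K$ and all large $T$. This gives locally uniform convergence, as $\eps\to0$, for all Lipschitz data. Both \eqref{E:scaled} and \eqref{E:effective} are contractions for the uniform distance, so the convergence extends to $UC$.
\end{proof}

\section{First order equations}\label{S:first}

We now assume the hypotheses of Theorem \ref{T:first}. The next lemma bounds the domain of dependence in terms of a modulus of continuity. The H\"older estimate then makes this bound polynomial.

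\begin{lemma}\label{L:doubling}
Let $K\ge1$ and $N\ge1$. Let $u,v$ solve \eqref{E:first} on $[0,N]$ and have a common concave modulus of continuity $\omega$ in $(x,t)$, with $\omega(r)\ge r$. Assume that
\[
	u(x,0)\le v(x,0)+K(|x|-R)_+.
\]
There is $C=C(q,A,K)$ such that, if $r>0$ and $R\ge CN\omega(r)/r$, then
\[
	u(0,t)\le v(0,t)+CN\omega(r)\qquad\text{for }0\le t\le N.
\]
\end{lemma}

\begin{proof}
Let $g$ be a $C^1$ function with $g=0$ on $(-\infty,0]$, $0\le g'\le1$, and $g(\varrho)\ge\varrho-1$. For a constant $C_1$ chosen below, set
\[
	\eta:=\frac{r^2}{2\omega(r)},\qquad V:=C_1\frac{\omega(r)}r,\qquad\delta:=3C_1\omega(r),
\]
and $\Psi(x,t):=2Kg(|x|+Vt-R+1)$. If $R\ge VN+2$, then $\Psi$ vanishes near $x=0$, and so it is $C^1$. The function
\[
	\Phi:=u(x,t)-v(y,s)-\frac{|x-y|^2+(t-s)^2}{2\eta}-\Psi(x,t)-\delta t
\]
attains its maximum over $(\RR^d\times[0,N])^2$. Let $\varrho$ be the distance between $(x,t)$ and $(y,s)$ at a maximum point. Comparison with the choice $(y,s)=(x,t)$ gives $\varrho^2\le2\eta\omega(\varrho)$. Since $\varrho^2/\omega(\varrho)$ is strictly increasing, $\varrho\le r$.

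Suppose that $t,s>0$, and put $a:=(t-s)/\eta$ and $p:=(x-y)/\eta$. Then
\[
	a+\delta+2KVg'+H(p+D\Psi,x,t)\le0\le a+H(p,y,s).
\]
We have $|D\Psi|\le2Kg'\le2K$ and $|a|\le2\omega(r)/r$. The first inequality and \eqref{A:growth} then give
\[
	A(1+|p|+|p+D\Psi|)^q\le C(1+|a|)\le C_1\frac{\omega(r)}r=V,
\]
where the middle inequality fixes $C_1=C_1(q,A,K)$. By \eqref{A:Lip},
\[
	\delta+2KVg'\le V(2Kg'+2r).
\]
That is, $\delta\le2C_1\omega(r)$, which is false.

Hence $t=0$ or $s=0$, and the assumption on the initial data gives $\max\Phi\le2\omega(r)$. The claim follows on evaluating $\Phi$ at $x=y=0$ and $s=t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:first}]
If the initial data are ordered everywhere, then $R$ is arbitrary in Lemma \ref{L:doubling}, and we may let $r\to0$. After a translation, this proves \eqref{CP}.

To prove \eqref{DD}, we may take $j=0$ and $x=0$. Let $u$ be the solution with $K$-Lipschitz datum $\phi$, and extend it by $u(\cdot,t)=\phi$ for $t<0$. The extension satisfies
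\[
	\del_tu+A^{-1}|Du|^q\le A+K^q\quad\text{and}\quad\del_tu+A|Du|^q\ge-A\qquad\text{for }t\le N.
\]
This includes $t=0$, because viscosity inequalities extend to the final time of an interval. By \eqref{E:crude} and \eqref{E:between}, the oscillation of $u$ on each unit cylinder is at most $M:=CN$, and we may assume $M\ge2K$. For $t_0\le N$, the function
\[
	(x,t)\mapsto M^{-1}u(x_0+x,t_0+M^{1-q}t)
\]
satisfies, up to an additive constant, the hypotheses of Lemma \ref{L:holder} with $A_1=A$ and $\nu=0$. Scaling back, and using the bound $M$ on the oscillation for time increments larger than $M^{1-q}/2$, we find that $u$ has the modulus
\[
	\omega(r)=CN^q(r^\alpha+r)\qquad\text{on }\RR^d\times[0,N],
\]
with $\alpha=\alpha(d,q,A)$. The same is true of the solution with datum $\psi$.

Let $\beta:=(q+1)/\alpha$ and $r:=N^{-\beta}$. Then $N\omega(r)\le C$ and $N\omega(r)/r\le CN^\beta$. If $\phi\le\psi$ in $B_R$, then $\phi\le\psi+2K(|x|-R)_+$. Lemma \ref{L:doubling} now gives \eqref{DD}, and Theorem \ref{T:criterion} applies.
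\end{proof}

\section{Second order equations}\label{S:second}

We now assume the hypotheses of Theorem \ref{T:second}. Multiplying a solution by a constant $\mu<1$ produces a coercive term, which absorbs the errors from doubling the variables. It also changes the strength of the noise, and Lemma \ref{L:path} is used a second time to control this.

\begin{lemma}\label{L:mu}
Let $K\ge1$, $R\ge0$ and $N\ge1$. Let $u,v$ solve \eqref{E:second} on $[0,N]$, with $u(0,0)=0$ and
\[
	-K\jb x\le u(x,0)\le v(x,0)+K(|x|-R)_+.
\]
There is $C$, independent of $R$ and $N$, such that, for $0<\delta\le1/2$ and $0\le t\le N$,
\[
	u(0,t)-v(0,t)\le C\delta\sum_{k<N}\DD_k+2K\exp\left(1+C\delta^{1-q}N-R\right).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: a strict subsolution.} Let $\tilde H(p,x,t):=H(p+D\xi,x,t)$. Since $D\xi$ and $D^2\xi$ are bounded, Young's inequality shows that $\tilde H$ satisfies \eqref{A:H2} with a larger deterministic constant. For $0<\mu\le1$,
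\[
	\frac{d}{d\mu}\left[\mu\tilde H(p/\mu,x,t)\right]=\left(\tilde H-p\cdot D_p\tilde H\right)(p/\mu,x,t)\le C-c|p|^q.
\]
Take $\mu:=1-\delta$. As $G$ is positively homogeneous and $|h|\le Cb$, the function $w:=\mu\tilde u$ satisfies
\begin{equation}\label{E:strict}
	\del_tw+G(D^2w+D^2\xi,x,t)+\tilde H(Dw,x,t)+h+c\delta|Dw|^q\le C\delta b(t).
\end{equation}

\emph{Step 2: doubling the variables.} Let $g(\varrho):=\log(1+e^\varrho)$, so that $0\le g''\le g'\le1$ and $\varrho_+\le g(\varrho)\le e^\varrho$. For $V,C_2,\varsigma>0$, define
\[
	\Psi(x,t):=\delta K\jb x+2Kg(\jb x+Vt-R)+C_2\delta\int_0^tb+\frac\varsigma{N-t}.
\]
We claim that $w-\tilde v\le\Psi$ for suitable $V$ and $C_2$. This holds at $t=0$. Also, $w-\tilde v-\Psi$ tends to $-\infty$ as $|x|\to\infty$ or $t\to N$. If the claim fails, then, for small $\eta$, the function
\[
	w(x,t)-\tilde v(y,t)-\Psi(x,t)-\frac{|x-y|^2}{2\eta}
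\]
has a maximum with $0<t<N$. By uniform continuity, $|x-y|^2/\eta\to0$ at the maximum as $\eta\to0$.

We apply the theorem on sums \cite[Theorem 8.3]{CIL} to $w-\Psi$ and $\tilde v$. It gives matrices $X,Y$ with
\[
	\begin{pmatrix}X&0\\0&-Y\end{pmatrix}\le\frac3\eta\begin{pmatrix}I&-I\\-I&I\end{pmatrix}
\]
such that, with $p:=(x-y)/\eta$ and $\hat p:=p+D\Psi$,
\begin{align*}
	\del_t\Psi+c\delta|\hat p|^q\le{}&C\delta b+G(Y+D^2\xi(y,t),y,t)-G(X+D^2\Psi+D^2\xi(x,t),x,t)\\
	&+\tilde H(p,y,t)-\tilde H(\hat p,x,t)+h(y,t)-h(x,t).
\end{align*}
By \eqref{A:G} and \eqref{A:f}, the difference of the $G$ terms is at most
\[
	\nu m_+(D^2\Psi)+C\frac{|x-y|^2}\eta+C|x-y|.
\]
The difference of the $h$ terms tends to zero. By \eqref{A:H2} and Young's inequality,
\begin{align*}
	\tilde H(p,y,t)-\tilde H(\hat p,x,t)&\le C(1+|\hat p|+|D\Psi|)^{q-1}|D\Psi|+C(1+|\hat p|)^q|x-y|\\
	&\le c\delta|\hat p|^q+C\delta+C\delta^{1-q}|D\Psi|^q
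\end{align*}
for $\eta$ small. Therefore, with $C_1$ independent of $V$ and $C_2$,
\begin{equation}\label{E:Psi}
	\del_t\Psi\le C_1\left(\delta b+m_+(D^2\Psi)+\delta^{1-q}|D\Psi|^q\right)+o(1).
\end{equation}
On the other hand,
\begin{gather*}
	\del_t\Psi\ge2KVg'+C_2\delta b,\qquad m_+(D^2\Psi)\le\delta K+4Kg',\\
	|D\Psi|^q\le2^q\left(\delta^qK^q+(2K)^qg'\right).
\end{gather*}
Since $b\ge1$, these bounds contradict \eqref{E:Psi} if $V=C\delta^{1-q}$ and $C$ and $C_2$ are large. This proves the claim.

\emph{Step 3: conclusion.} Let $\varsigma\to0$, and write $u-v=(w-\tilde v)+\delta\tilde u$. By \eqref{E:between}, $\tilde u(0,t)\le A+\sum_{k<N}\DD_k$. Moreover, $\int_0^Nb\le2\sum_{k<N}\DD_k$. The result follows on evaluating the claim at $x=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:second}]
The normalization $u(0,0)=0$ is achieved by subtracting the same constant from $u$ and $v$. If the initial data are ordered everywhere, then Lemma \ref{L:mu} applies with some $K$ and every $R$. Letting $R\to\infty$ and then $\delta\to0$ proves \eqref{CP}, after a translation. For $K$-Lipschitz data that are ordered in $B_R$, we apply the lemma with $2K$ in place of $K$, $\delta=1/(2N)$, and $R=C_KN^q$ with $C_K$ large. This gives \eqref{DD} with $\beta=q$, and Theorem \ref{T:criterion} applies.
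\end{proof}

\section{Applications}\label{S:apps}

Let $a$, $V$ and $f$ be smooth random fields with bounded derivatives that jointly satisfy \eqref{A:random}. Assume that $V$ is bounded, that $a$ lies between two positive constants, and that $f$ satisfies \eqref{A:f}. Theorem \ref{T:first} applies to
\[
	\del_tu+a(x,t)\big(2+\sin(\del_{x_1}u)\big)|Du|^q=V(x,t),
\]
whose Hamiltonian has sublevel sets that are not star-shaped at arbitrarily high levels. For $d\ge2$, Theorem \ref{T:second} applies, with $q=4$, to the growth model
\[
	du=\left[\Delta u+(\del_{x_1}u)^2-(\del_{x_2}u)^2-a(x,t)|Du|^4\right]dt+f(x,t)\cdot dB,
\]
whose Hamiltonian has a saddle at the origin. In both cases, an interface with initial slope $p$ has the deterministic asymptotic velocity $-\oH(p)$.

We finally check that \eqref{E:rateaffine} is sharp. Take $G=0$, $H=|p|^q$, $d_0=1$ and $f=1$ in Theorem \ref{T:second}. Then $\oH(p)=|p|^q$ and $u^\eps-\ou=\eps B(t/\eps)$. At $t=1$, this is a Gaussian variable of variance $\eps$. A threshold that it exceeds with probability at most $C\eps^\gamma$ must be at least $c(\eps|\log\eps|)^{1/2}$ for small $\eps$. For Theorem \ref{T:first}, take
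\[
	H(p,x,t)=|p|^q+\sum_{k\in\ZZ}\zeta_k\chi(t-k),
\]
where the $\zeta_k$ are independent symmetric signs and $\chi\in C_c^\infty((0,1))$ has integral one. At times $t\in\eps\ZZ$, the error $u^\eps-\ou$ is $\eps$ times a simple random walk of length $t/\eps$. The same conclusion follows from the moderate deviations of the walk.

\appendix

\section{Controlling the random constants}\label{S:app}

\begin{proof}[Proof of Lemma \ref{L:path}]
Set $t_0:=k$. Let $t_{i+1}$ be the minimum of $k+1$ and the first time after $t_i$ at which $|B-B(t_i)|=1/2$. Let $\mathcal N_k$ be the first $i$ for which $t_i=k+1$. On $[t_i,t_{i+1}]$, let $\oB$ run monotonically along the segment from $B(t_i)$ to $B(t_{i+1})$, smoothly and with zero velocity at the endpoints. The three stated properties of $\oB$ follow.

Let $\zeta_1,\zeta_2,\dots$ be independent copies of the exit time of $B$ from the ball of radius $1/2$. By the strong Markov property,
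\[
	\PP(\mathcal N_k>i)=\PP(\zeta_1+\dots+\zeta_i<1)\le e\left(\EE e^{-\zeta_1}\right)^i,
\]
so $\mathcal N_k$ has moments of all orders.
\end{proof}

The last lemma is a consequence of an inequality of Bercu and Touati \cite{BT}, whose short proof we include.

\begin{lemma}\label{L:martingale}
For all $\gamma\ge1$, $N\ge1$ and $j\ge0$,
\[
	\PP\bigg(\sum_{k=j}^{j+N}\DD_k^2>CN\bigg)\le CN^{-\gamma}.
\]
Moreover, if $\Delta_1,\dots,\Delta_N$ are martingale differences for a filtration $(\FF_k)$ and
\[
	Y:=\sum_{k=1}^N\left(\Delta_k^2+\EE[\Delta_k^2\,|\,\FF_{k-1}]\right)\le C_*\sum_{k=j}^{j+N}\DD_k^2,
\]
then $\PP(|\sum_{k=1}^N\Delta_k|>C\Gamma(N))\le CN^{-\gamma}$, where $C$ depends also on $C_*$. In particular, this applies to the sums $\sum_{k=j}^{j+n-1}(\DD_k-\EE\DD_0)$ with $n\le N$.
\end{lemma}

\begin{proof}
The $\DD_k^2$ are i.i.d.\ with all moments. By the Marcinkiewicz-Zygmund inequality, the centered sum has $2\gamma$-th moment at most $CN^\gamma$, and the first claim follows from Markov's inequality.

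For all $x\in\RR$ we have $e^{x-x^2/2}\le1+x+x^2/2$. Hence, for $\lambda\in\RR$,
\[
	\EE\left[e^{\lambda\Delta_k-\lambda^2\Delta_k^2/2}\,\Big|\,\FF_{k-1}\right]\le\exp\left(\frac{\lambda^2}2\EE[\Delta_k^2\,|\,\FF_{k-1}]\right),
\]
and so $\EE\exp(\lambda\sum_k\Delta_k-\lambda^2Y/2)\le1$. Taking $\lambda=\pm s/y$ gives
\[
	\PP\bigg(\Big|\sum_{k=1}^N\Delta_k\Big|\ge s,\ Y\le y\bigg)\le2e^{-s^2/(2y)}.
\]
We conclude by taking $y=CN$, using the first claim, and choosing $s$ to be a large multiple of $\Gamma(N)$.
\end{proof}

\end{document}
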